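\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Adv}{\mathrm{Adv}}
\title{The Quantum Complexity of Chain Joins}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

In 1997 Cockshott \cite{Cockshott} used Grover's search \cite{Grover} to put
an upper limit on the quantum cost of the relational operations. In the worst
case his join takes the square root of the number of steps of a classical
nested loop. Quantum walks have since reduced the number of queries needed to
find a matching pair in two tables of $N$ rows to $O(N^{2/3})$
\cite{Ambainis}, which is optimal \cite{AS}. For a value common to $k$ tables,
the exponent is that of $k$-distinctness, $\frac34-\frac{1}{4(2^k-1)}$. Belovs
gave the algorithm in 2012 and the matching lower bound in 2026
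\cite{Belovs12,Belovs26}. The same exponent governs the search for a $k$-cycle
in the edge list of a graph of low degree \cite{GWWZ}.

Lower bounds with exponent close to 1 are known for arithmetic conditions such
as $k$-sum \cite{BS}, and for joins shaped like large cliques \cite{GZ}. No
linear-time classical algorithm is known for those problems. Acyclic joins are
different, since Yannakakis' algorithm \cite{Yannakakis} tests them for
emptiness in linear time. The lower bounds that we know of for acyclic joins
all have exponent below $3/4$, and the search for a common value drops to
$O(\sqrt N)$ queries once the tables are indexed. One might therefore hope that
a quantum computer saves a fixed power of $N$ on every acyclic join.

We show that it does not, even for a chain of two-column tables with an index
on every column. For a chain of $k$ tables of $N$ rows, finding a single tuple
of the join takes
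\begin{equation}\label{eq:main}
 \Omega\bigl(N^{1-\varepsilon_k}\bigr)\ \text{queries},\qquad
 \varepsilon_k=O\!\left(\frac{\log\log k}{\log k}\right).
\end{equation}
This is Theorem~\ref{thm:tables}. For relations stored as $n\times n$ bit
matrices, Theorem~\ref{thm:bitmaps} gives $\Omega(n^{3/2-\varepsilon_k})$. The
limiting exponents $1$ and $3/2$ are both best possible.

The second bound also applies to the detection of a directed path of length
$k$ in an adjacency matrix. Cornelissen, Gilani and Patro \cite{CGP} solve
that problem with $\widetilde O(n^{3/2-\alpha_k})$ queries, where $\alpha_k>0$
tends to zero. Their lower bound rests on graph collision, for which only a
$\sqrt{\log n}$ factor beyond the search bound has been proved \cite{GC}. We
know of no earlier lower bound for paths with exponent above 1. Our bound holds
for long odd cycles too, where the previous bound was $\Omega(n^{13/12})$
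\cite{CGZ}.

\medskip

Following Codd \cite{Codd}, we take a {\em relation} to be a finite set of
tuples. We store it as a table with $O(\log N)$ bits to a row. A {\em row
query} returns the row at a given position. In an {\em indexed} table a query
may also ask, for the ordering of the table by any column,
\begin{itemize}
\item for the row at a given position in that ordering;
\item for the range of positions at which the column has a given value;
\item whether a given row is present, and at what position.
\end{itemize}
Queries may be made in superposition, other computation is free, and an
algorithm may fail with probability $1/3$. Two indexed queries prepare the
uniform superposition of the rows. Lower bounds in this model therefore also
cover uniformly superposed relations of the kind used in \cite{Cockshott}.

Selection is a search, and projection of a sampled tuple needs no queries, so
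we concentrate on the join. Cockshott's problem, extended to a fixed number $k$
of relations, is to draw one row from each with probability proportional to a
known nonnegative function $\omega$ of the $k$ rows. This weight is their
similarity, multiplied by any probabilities stored with them.

An upper limit for this problem follows from standard tools. Subset finding
\cite{Ambainis,CE,MNRS} finds $k$ rows whose positions and contents satisfy any
given predicate, or reports that there are none, in $O(N^{k/(k+1)})$ row
queries. Give each $k$-tuple of positions an independent exponential variable
$\xi$ of mean 1. Among tuples of positive weight, the one minimising
$\xi/\omega$ has the required distribution. The possible scores form a known
list of length $N^{O(1)}$, so binary search finds the minimum with $O(\log N)$
calls to subset finding. Repeating each call $O(\log N)$ times gives a sampler
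with error $1/N$ and cost
\begin{equation}\label{eq:upper}
 O\bigl(N^{1-1/(k+1)}\log^2N\bigr).
\end{equation}
The saving in the exponent vanishes as $k$ grows. We prove that it must do so
even for the {\em chain join}
\begin{equation}\label{eq:chain}
 R_1(A_0,A_1)\bowtie R_2(A_1,A_2)\bowtie\dots\bowtie R_k(A_{k-1},A_k),
\end{equation}
which consists of all $(a_0,\dots,a_k)$ with $(a_{h-1},a_h)\in R_h$ for every
$h$.

\medskip

A tuple of (\ref{eq:chain}) is a path through a layered graph, and the proof is
phrased in those terms.
\begin{itemize}
\item A {\em network} of {\em length} $\kappa$ is a directed graph with layers
$0,\dots,\kappa$, in which every edge leads from one layer to the next. Its
{\em size} is its number of vertices and edges. It has $G$ {\em wires} if $G$
vertices of the first layer are numbered as inputs and $G$ of the last as
outputs. Some of its edges may be {\em marked}.
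\item A {\em configuration} $x\in\{0,1\}^E$, where $E$ is the edge set, says
which edges are {\em open}. It {\em carries} $z\in\{0,1\}^G$ if there is an
open path from input $i$ to output $j$ exactly when $i=j$ and $z_i=1$.
\item A {\em test} is a function $P:\{0,1\}^E\to[-1,1]$, written as a
multilinear polynomial. It has {\em type} $(D,d)$ if its total degree is less
than $D$ and its degree in the marked edges is less than $d$.
\item An {\em encoding} gives a distribution $\nu_z$ on configurations for each
$z$. It is {\em $\eta$-secure} against a class of tests if a sample of $\nu_z$
carries $z$ with probability at least $1-\eta$, and
$|\E_{\nu_z}P-\E_{\nu_{z'}}P|\le\eta$ for all $z,z'$ and all $P$ in the class.
\end{itemize}
The acceptance probability of an algorithm making $T$ queries to $x$ is a test
of degree at most $2T$ \cite{BBCMW}. We therefore want a one-wire network of
constant length that is secure against tests of degree nearly equal to its
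size.

The construction has a large parameter $m$. We first build a network with
$O(m^5)$ edges per wire, of which only $O(1)$ are marked. It resists tests of
degree about $m$ in the marked edges, even when their degree in the other edges
is far higher. We then hide the marked edges inside further networks of the
same kind. Because the marked edges are few, each round multiplies the degree
by $m$ while the size stays at $O(m^5)$ per wire. After five rounds the gain in
degree equals the cost in size. Repeated substitution of that network for all
edges then drives the exponent to 1.

Several ingredients have precedents. Bogdanov, Ishai, Viola and Williamson
\cite{BIVW} connected secret sharing with polynomial approximation. Recursive
amplification of approximate degree towards linear is due to Bun and Thaler
\cite{BT}, and was carried to DNF formulas of constant width by Sherstov
\cite{Sherstov}. Those formulas have polynomial size, whereas we need a network
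hardly larger than the degree. Behnezhad, Roghani and Rubinstein \cite{BRR}
used a hierarchy of decoys to prove classical lower bounds for matching.
Treating an expectation as a polynomial in an auxiliary integer comes from the
collision bound \cite{AS}. Our use of it is closest to that of Ambainis, Childs
and Liu \cite{ACL} and of Zhandry \cite{Zhandry}.

\medskip

We begin with the means of substituting one network into another. The first
lemma is standard duality. For a signed measure $\mu$ on a finite set, write
$\mu(P)=\sum_x\mu(x)P(x)$. Say that $\mu$ is {\em $\eta$-small} on a linear
space $V$ of functions if $|\mu(P)|\le\eta\|P\|_\infty$ for all $P\in V$.

\begin{lemma}\label{lem:dual}
If $\mu$ is $\eta$-small on $V$, it agrees on $V$ with a signed measure of
$\ell_1$ norm at most $\eta$. If $\mu_h$ is $\eta$-small on $V_h$ for
$h=1,\dots,K$, then $\bigotimes_h\mu_h$ is $\eta^K$-small on $\bigotimes_hV_h$.
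\end{lemma}

\begin{proof}
The first statement is the Hahn--Banach theorem. For the second, replace each
$\mu_h$ by the measure that the first provides. The product is unchanged on
$\bigotimes_hV_h$ and now has $\ell_1$ norm at most $\eta^K$.
\end{proof}

\begin{lemma}\label{lem:blocks}
Let $S,G,t$ be positive integers with $G\mid S$ and $S\ge2tG^3$. A set of $S$
elements has two partitions into blocks of size $G$ such that a union of at
most $t$ blocks of the first and a union of at most $t$ blocks of the second
always share fewer than $4t$ elements.
\end{lemma}

\begin{proof}
It suffices to consider unions of exactly $t$ blocks. Fix the first partition
and choose the second uniformly at random. The probability of failure is at
most
\[
 \binom{S/G}{t}^{2}\binom{tG}{4t}\Bigl(\frac{tG}{S}\Bigr)^{4t}
 \le\Bigl(\frac{\mathrm eS}{tG}\Bigr)^{2t}
    \Bigl(\frac{\mathrm etG^2}{4S}\Bigr)^{4t}
 =\Bigl(\frac{\mathrm e^3tG^3}{16S}\Bigr)^{2t}<1.\qedhere
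\]
\end{proof}

\begin{lemma}\label{lem:subst}
Let $t,D$ be positive integers, and suppose that
\begin{itemize}
\item $\cN$ has length $\kappa$, marked edge set $F$, and an encoding that is
$\delta$-secure against tests of type $(tD+4t,4t)$;
\item $\cG$ has $G$ wires, length $\ell\ge1$, size at most $\beta G$, and an
encoding that is $\eta$-secure against tests of degree less than $D$;
\item $S$ is a multiple of $G$ with $S\ge\max(|F|,2tG^3)$ and
$8\kappa S\eta\le1$.
\end{itemize}
Then there is a network with the same number of wires as $\cN$, of length
$\kappa(2\ell+3)$ and size $O(\ell\cdot\mathrm{size}(\cN)+\kappa\beta S)$, with
an encoding that is $(2\delta+16\kappa S\eta)$-secure against tests of degree
less than $tD$.
\end{lemma}

\begin{proof}
We turn an arbitrary configuration $x$ of $\cN$ into a random configuration
$x'$ of a new network. Pad $F$ to $S$ elements, with $x_e=0$ on the padding,
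and take the two partitions of Lemma~\ref{lem:blocks}. Choose
$y^1\in\{0,1\}^F$ uniformly and put $y^2_e=y^1_e\oplus x_e$. For each layer of
edges of $\cN$, each $a\in\{1,2\}$, each $v\in\{0,1\}$ and each block $B$ of
partition $a$, take a copy of $\cG$ with wires indexed by $B$. Encode in it the
string $(\mathbf1[y^a_e=v])_{e\in B}$, using fresh randomness. There are at
most $4\kappa S$ copies.

Replace a marked edge $e$ by two parallel connections, one for each $v$, made
from the copies belonging to its layer. Connection $v$ runs through the wire
for $\mathbf1[y^1_e=v]$ and then the wire for $\mathbf1[y^2_e=1-v]$. Three
permanently open edges attach these wires to each other and to the ends of $e$.
Replace an unmarked edge $e$ by a path of length $2\ell+3$, whose first edge
has state $x_e$ and whose other edges are open. The length and size are as
stated. If every copy carries its string, the open paths between consecutive
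old layers join exactly the pairs joined by open edges of $x$. Drawing $x$ from
the encoding of $\cN$ therefore gives an encoding that fails with probability
at most $\delta+4\kappa S\eta$.

Let $P$ be a test of degree less than $tD$, and let $\nu$ be the encoding of
$\cG$. By Lemma~\ref{lem:dual} applied to $\nu_z-\nu_0$, each $\nu_z$ is within
$\ell_1$ distance $\eta$ of a signed measure $\tilde\nu_z$ that agrees with
$\nu_0$ on polynomials of degree less than $D$. Let $Q(x)$ be the value of
$\E[P(x')\mid x]$ when $\tilde\nu$ replaces $\nu$ in every copy. For all $x$,
\begin{equation}\label{eq:Q}
 \bigl|Q(x)-\E[P(x')\mid x]\bigr|\le(1+\eta)^{4\kappa S}-1\le8\kappa S\eta\le1.
\end{equation}

Consider one monomial of $P$. Fewer than $t$ copies contain $D$ or more of its
variables. Every other copy contributes a factor that does not depend on the
string encoded in it. What remains is a monomial of degree less than $tD$ in
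the unmarked $x_e$, multiplied by a function of $y^1|_U$ and $y^2|_{U'}$. Here
$U$ and $U'$ are unions of fewer than $t$ blocks of the respective partitions.
One share of a bit is uniform by itself, so the joint law of $y^1|_U$ and
$y^2|_{U'}$ depends only on $x|_{U\cap U'}$. Since $|U\cap U'|<4t$, the
function $Q/2$ is a test of type $(tD+4t,4t)$. The expectations of $Q$ for any
two messages thus differ by at most $2\delta$, and (\ref{eq:Q}) completes the
proof.
\end{proof}

\medskip

We now build the {\em basic network}. From here on $m$ is a sufficiently large
multiple of 4. Constants in $O(\cdot)$ may depend on the fixed integer
parameters, but not on $m$. Fix integers $c\ge2$ and $\tau\ge6c+10$, and put
\[
 M=m^\tau,\qquad q=\frac1{mM}.
\]
The {\em heads} are the words of $W=[m]^\tau$. The wires are indexed by a set
$I$ of $M/2$ words from a separate copy of $[m]^\tau$. A {\em route} from
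$i\in I$ to $w\in W$ is a triple $(i,w,\lambda)$, where $\lambda\in[m^4]$ is
its {\em lane}. As in a butterfly network, it visits the {\em stops}
\[
 (h,\ w_1\cdots w_h\,i_{h+1}\cdots i_\tau,\ \lambda),\qquad h=0,\dots,\tau.
\]
The routes through a stop of level $h$ have at most $m^h$ possible origins and
$m^{\tau-h}$ possible heads, so there are at most $M$ of them.

A {\em packet} is a route together with one bit, its {\em sign}. To encode
$z\in\{0,1\}^I$, make the following independent choices.
\begin{enumerate}
\item Give each $a\in I\cup W$ a uniform bit $\sigma_a$, its {\em spin}.
\item Choose a uniform injection $\pi:I\to W$. For each $i$, send a {\em true}
packet from $i$ to $\pi(i)$ in a uniform lane, with sign
$\sigma_i\oplus\sigma_{\pi(i)}\oplus z_i$.
\item On each route $(i,w,\lambda)$, independently with probability $q$, send a
{\em decoy} packet with sign $\sigma_i\oplus\sigma_w$.
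\end{enumerate}
A wire thus sends $m^3$ decoys on average. The first half of the network has
the following edges. Here $b,b'$ are bits, and $v,v'$ are consecutive stops of
some route.
\begin{center}
\begin{tabular}{lp{6.2cm}}
edge & open when\\ \hline
$i\to(i,b)$, marked & $b=\sigma_i$\\
$(i,b)\to((0,i,\lambda),b')$ & exactly one packet visits $(0,i,\lambda)$, and
its sign is $b\oplus b'$\\
$(v,b)\to(v',b)$ & exactly one packet visits $v$, and it goes on to $v'$\\
$((\tau,w,\lambda),b)\to(w,b)$ & always\\
$(w,b)\to w$, marked & $b\ne\sigma_w$
\end{tabular}
\end{center}
The second half is the mirror image of the first, with the same edges open. It
leads from the heads to the outputs. The network has length $2\tau+8$, size
$O(m^5M)$ and $6M$ marked edges.

An open path from input $i$ must follow a single packet, which is alone at each
of its stops of level less than $\tau$. If the packet has sign $s$ and head
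$w$, the path reaches $(w,\sigma_i\oplus s)$. It can enter $w$ exactly when
$s\ne\sigma_i\oplus\sigma_w$, that is, when the packet is true and $z_i=1$.
Since $\pi$ is injective, input $i$ can reach output $j$ only if $i=j$ and
$z_i=1$. The network never makes a false connection.

A wanted connection is lost only if its true packet meets another packet. At a
stop of level $h$ on its route, the expected number of decoys is at most
$qM=1/m$. The expected number of other true packets is at most
$m^h\cdot m^{-h}\cdot m^{-4}$. Hence
\begin{equation}\label{eq:loss}
 \Pr[\text{a given wanted connection is lost}]\le2\tau/m.
\end{equation}

The next lemma is the main step. It uses Markov's inequality for polynomials:
if $p$ has degree at most $L$, then on an interval of length $a$ we have
$\max|p'|\le(2L^2/a)\max|p|$.

\begin{lemma}\label{lem:bit}
If $z$ and $z'$ differ in one bit, then every test $P$ of type $(m^c,4m)$ on
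the basic network satisfies $|\E_{\nu_z}P-\E_{\nu_{z'}}P|=O(1/m)$.
\end{lemma}

\begin{proof}
Let the strings differ on wire $i$, and put
\[
 D=m^c,\qquad L=mD,\qquad r_{\max}=mL^2.
\]

{\em Conditioning.} Call a head {\em free} if it is not $\pi(j)$ for any
$j\ne i$. More than half of the heads are free. Divide
$(I\setminus\{i\})\cup W$ into {\em cells}: the pairs $\{j,\pi(j)\}$ for
$j\ne i$, and the free heads taken singly. Condition on
\begin{itemize}
\item the true packets of all wires $j\ne i$, with their signs;
\item the spin $\sigma_i$;
\item the collection of packets leaving $i$, with their signs, but without
saying which of them is true.
\end{itemize}
Within a cell, either spin now determines the other. We refer to the spin of
its head as the spin of the cell.

Let the packets leaving $i$ have heads $w_1,\dots,w_u$. Call the data {\em
good} if these heads are distinct, $u\le2m^3$, and at least $m^3/4$ of them are
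free. By Chebyshev's inequality and a union bound over pairs, the data are good
except with probability $O(m^{-3}+m^6/M)=O(1/m)$. We assume from now on that
they are good. The $u$ distinct cells containing $w_1,\dots,w_u$ are the {\em
roots}.

Before we condition on the signs $s_1,\dots,s_u$ of the packets leaving $i$,
the root spins are independent and uniform. These signs are therefore
independent and uniform, whatever $z_i$ is and whichever packet is true. It
follows that good data have the same probability under $z$ as under $z'$. Each
packet with a free head is equally likely to be the true one, because all
routes have the same decoy probability. So, given the data, the index $a^*$ of
the true packet is uniform on $T=\{a:w_a\text{ is free}\}$.

Describe the root spins by $y\in\{0,1\}^u$, where
$y_a=s_a\oplus\sigma_i\oplus\sigma_{w_a}$. Then $y=0$ if $z_i=0$, and $y$ is the
unit vector $\mathbf e_{a^*}$ if $z_i=1$. What remains random are the
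independent uniform spins of the other cells and the decoys from the wires
$j\ne i$. For every $y\in\{0,1\}^u$, let $f(y)$ be the expectation of $P$ over
these choices, with the data held fixed and the root spins set by $y$. It
suffices to prove
\begin{equation}\label{eq:goal}
 \Bigl|\frac1{|T|}\sum_{a\in T}f(\mathbf e_a)-f(0)\Bigr|=O(1/m).
\end{equation}
We do so by approximating $f$ with a polynomial of degree less than $4m$.

{\em A family of experiments.} Let $r$ be an integer with
$1\le r\le r_{\max}$, and note that $rq\le1$. Give all roots colour 1, and give
every other cell an independent uniform colour in $[r]$. On a route from a wire
$j\ne i$, send a decoy with probability $rq$ if its two ends lie in cells of
the same colour, and send none otherwise. These choices are independent given
the colours. Spins, signs and open edges follow the same rules as before. Let
$f_r(y)$ be the resulting expectation of $P$. Then $|f_r|\le1$ and $f_1=f$.

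A set $H$ of routes from wires $j\ne i$ defines a multigraph on the cells.
Merge all roots into one vertex, and let $\rho(H)$ be the number of edges
outside a spanning forest of the result. Every edge of $H$ has ends of equal
colour with probability $r^{-(|H|-\rho(H))}$. Therefore
\begin{equation}\label{eq:moment}
 \Pr[\text{every route of $H$ has a decoy}]=q^{|H|}r^{\rho(H)}.
\end{equation}

{\em Approximation by a polynomial in $r$.} Write
$P=\sum_\chi\hat P(\chi)\chi$ in the Fourier basis. There are at most
$(|E|+1)^D=m^{O(D)}$ terms, and $|\hat P(\chi)|\le1$. Each character $\chi$
involves fewer than $D$ edges, of which fewer than $4m$ are marked.

Fix $\chi$. Its unmarked edges are determined by the packets that visit some
set $X$ of at most $D$ stops. Let $\mathcal A$ be the set of routes from wires
$j\ne i$ that visit $X$, and let $Z\subseteq\mathcal A$ be those that receive a
decoy. Let $\psi(H,y)\in[-1,1]$ be the average of $\chi$ over the non-root
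spins when $Z=H$. The set $Z$ is independent of the spins, so the expectation
of $\chi$ in experiment $r$ is $\E_r\psi(Z,y)$. M\"obius inversion gives
\[
 \psi(Z,y)=\sum_{H\subseteq Z}\psi^*(H,y),\qquad
 \psi^*(H,y)=\sum_{H'\subseteq H}(-1)^{|H\setminus H'|}\psi(H',y),
\]
and $|\psi^*(H,y)|\le2^{|H|}$. Keep only the terms with $|H|<L$. This makes no
error if $|Z|<L$. If $|Z|\ge L$, then
$\binom{|Z|}{l}\le\binom{|Z|}{L}\binom Ll$ for $l<L$, so the error is at most
\begin{equation}\label{eq:trunc}
 1+\sum_{l<L}2^l\binom{|Z|}{l}\le3^L\binom{|Z|}{L}.
\end{equation}

To bound its expectation, build a set $H\subseteq\mathcal A$ of size $L$ one
route at a time. A new route raises $\rho$ by at most one. It can do so only if
its ends lie in a single cell, or if both lie among the at most $2L+u$ cells
that are roots or have already been used. The routes through a given stop have
either at most $\sqrt M$ possible origins or at most $\sqrt M$ possible heads.
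A cell contains at most one origin and one head. Hence at most
$(2L+u+1)\sqrt M$ routes through a given stop raise $\rho$. Moreover,
\[
 r(2L+u+1)\le5mL^3=5m^{3c+4}\le\sqrt M.
\]
Adding a route multiplies (\ref{eq:moment}) by $q$, or by $qr$ if it raises
$\rho$. The sum of these factors over all choices of the new route is thus at
most $2DqM\le D$. Each set arises in $L!$ orders, so
\[
 \E_r\binom{|Z|}{L}=\sum_{H\subseteq\mathcal A,\ |H|=L}q^Lr^{\rho(H)}
 \le\frac{D^L}{L!}.
\]
The expectation of (\ref{eq:trunc}) is therefore at most $(3\mathrm e/m)^L$.
Restoring the dependence on $\chi$, define
\[
 \varphi(r,y)=\sum_\chi\hat P(\chi)
 \sum_{H\subseteq\mathcal A_\chi,\ |H|<L}\psi^*_\chi(H,y)\,q^{|H|}r^{\rho(H)}.
\]
This is a polynomial in $r$ of degree less than $L$. For $r=1,\dots,r_{\max}$
and all $y$,
\[
 |\varphi(r,y)-f_r(y)|\le m^{O(D)}(3\mathrm e/m)^{mD}\le1/m.
\]

{\em Passing to $r=0$.} Fix $y$, and let $\Lambda$ be the maximum of
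$|\partial\varphi/\partial r|$ on $[0,r_{\max}]$. Every point of this interval
is within distance 1 of an integer in $\{1,\dots,r_{\max}\}$, so
$|\varphi|\le2+\Lambda$ throughout. Markov's inequality gives
$\Lambda\le(2/m)(2+\Lambda)$, and hence $\Lambda\le8/m$. Thus
\begin{equation}\label{eq:zero}
 |f(y)-\varphi(0,y)|\le9/m\qquad\text{for all }y\in\{0,1\}^u.
\end{equation}

Only sets with $\rho(H)=0$ contribute to $\varphi(0,y)$, and their subsets also
have $\rho=0$. Such a set $H$ is a forest on the cells, with at most one root
in each tree. Count an isolated cell as a tree. In place of the non-root spins,
take as variables the signs of the decoys on $H$, together with the spin of one
cell from each tree that has no root. For each $y$ this change of variables is
a bijection, so the new variables are independent and uniform.

Fix their values. Every packet that visits $X$ now has a fixed sign, so the
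unmarked edges of $\chi$ do not depend on $y$. A marked edge depends on a
single spin. That spin is either fixed, or is a fixed bit plus the coordinate
$y_a$ of the root of its tree. So $\chi$ depends on fewer than $4m$ coordinates
of $y$. Averaging shows that $\psi(H,\cdot)$ has degree less than $4m$. The
same is then true of $\varphi(0,\cdot)$.

{\em Conclusion.} Let $p(\theta)$ be the expectation of $\varphi(0,y)$ when the
$y_a$ with $a\in T$ are independently 1 with probability $\theta$, and the
others are 0. Then $p$ has degree less than $4m$, and $|p|\le2$ on $[0,1]$ by
(\ref{eq:zero}). Markov's inequality gives
\[
 \Bigl|\sum_{a\in T}\bigl(\varphi(0,\mathbf e_a)-\varphi(0,0)\bigr)\Bigr|
 =|p'(0)|\le64m^2.
\]
Dividing by $|T|\ge m^3/4$ and using (\ref{eq:zero}) proves (\ref{eq:goal}).
\end{proof}

\medskip

Repetition now removes the losses, and splitting the message into shares hides
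all of its bits together.

\begin{lemma}\label{lem:amp}
Fix integers $c\ge2$, $\tau\ge6c+10$ and $A\ge1$, and let $M=m^\tau$. There is
a network with $M/2$ wires, length $(A+\tau+1)(2\tau+8)$, size $O(m^5M)$ and
$O(M)$ marked edges, with an encoding that is $m^{-A}$-secure against tests of
type $(m^c,4m)$.
\end{lemma}

\begin{proof}
Put $K=A+\tau+1$. Choose $z^1,\dots,z^K$ uniformly subject to
$z^1\oplus\dots\oplus z^K=z$. Take vertices $(h,i,b)$ for $0\le h\le K$,
$i\in I$ and $b\in\{0,1\}$. The inputs are the $(0,i,0)$ and the outputs are
the $(K,i,1)$. For $h\ge1$, stage $h$ contains $K$ parallel copies of the basic
network for each pair of bits $b,v$. In these copies wire $i$ runs from
$(h-1,i,b)$ to $(h,i,b\oplus v)$, and the string
$(\mathbf1[z^h_i=v])_{i\in I}$ is encoded independently in each.

No copy makes a false connection. By (\ref{eq:loss}), the probability that some
wanted connection is lost in all $K$ of its copies is
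$O(M)(2\tau/m)^K\le m^{-A}$. Otherwise the network carries $z$.

Now change one bit $z_i$, and condition on the shares of all other bits. Let
$\mu_h^v$ be the law of stage $h$ when $z^h_i=v$. Let $V_h$ be the space spanned
by the tests of type $(m^c,4m)$ on that stage. Fixing some variables of a test
preserves its type, so Lemma~\ref{lem:bit} can be applied to the $4K$ copies in
turn. It shows that $\mu_h^0-\mu_h^1$ is $O(1/m)$-small on $V_h$. The laws of
the whole configuration for $z_i=0$ and $z_i=1$ differ by
\[
 2^{1-K}\bigotimes_{h=1}^K(\mu_h^0-\mu_h^1).
\]
Every test of type $(m^c,4m)$ lies in $\bigotimes_hV_h$. By
Lemma~\ref{lem:dual}, its expectation changes by $O(m^{-K})$. Any two messages
differ in at most $M/2$ bits, and $O(Mm^{-K})\le m^{-A}$.
\end{proof}

The first recursion raises the degree without raising the power of $m$ in the
size per wire. Put $\tau_0=0$ and $\tau_{s+1}=3\tau_s+22$.

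\begin{lemma}\label{lem:inner}
Fix integers $s\ge0$ and $A\ge1$. There is a network with $G$ wires, where
$1\le G\le m^{\tau_s}$, of size $O(m^5G)$, with an encoding that is
$m^{-A}$-secure against tests of degree less than $m^s$. Its length is at most
$C_sA^s$, where $C_s$ depends only on $s$.
\end{lemma}

\begin{proof}
For $s=0$ the tests are constant, and a single edge will do. To pass from $s$
to $s+1$, put $c=s+2$ and $\tau=\tau_{s+1}$. Then $\tau\ge6c+10$. Take $\cN$
from Lemma~\ref{lem:amp} with $A+1$ in place of $A$. Take $\cG$, with $G$
wires, from the induction hypothesis with $A+\tau+1$ in place of $A$.

Apply Lemma~\ref{lem:subst} with $t=m$ and $D=m^s$, noting that
$tD+4t\le m^c$. Since $2tG^3\le M$ and $|F|=O(M)$, we may take $S=O(M)$. The
result has $M/2$ wires and size $O(m^5M)$. Against tests of degree less than
$m^{s+1}$, its security parameter is
\[
 2m^{-A-1}+O(M)\,m^{-A-\tau-1}\le m^{-A}.
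\]
Its length is at most
$(A+\tau+2)(2\tau+8)\bigl(2C_s(A+\tau+1)^s+3\bigr)\le C_{s+1}A^{s+1}$ for a
suitable $C_{s+1}$.
\end{proof}

The second recursion uses the case $s=5$. Write $g=\tau_5$.

\begin{lemma}\label{lem:outer}
There is an absolute constant $C$ with the following property. For each fixed
integer $J\ge1$ and all large $N$, there is a one-wire network of length at
most $(CJ)^{5J}$ and size at most $N$, for which deciding whether an open path
joins input to output takes $\Omega(N^{1-g/J})$ quantum queries to the
configuration.
\end{lemma}

\begin{proof}
Take $\cG$ from Lemma~\ref{lem:inner} with $s=5$ and $A=5J+3g+1$. Let it have
$G\le m^g$ wires and length $\ell$. Then $2\ell+3\le(CJ)^5$ for an absolute
constant $C$. For $j=1,\dots,J$ we construct a one-wire network $\cN_j$ of
length at most $(2\ell+3)^j$ and size $O(m^{5j+3g})$. Its encoding will be
$O(1/m)$-secure against tests of degree less than
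\[
 D_j=4(m^5/4)^j.
\]
For $\cN_1$, use one wire of $\cG$ and encode 0 on the others. Given $\cN_j$,
mark all its edges, and apply Lemma~\ref{lem:subst} with $t=D_j/4$ and $D=m^5$.
Because every edge is marked, the tests of type $(tD+4t,4t)$ are just those of
degree less than $D_j$. We may take $S=O(m^{5j+3g})$, so that $Sm^{-A}=O(1/m)$.
The lemma yields $\cN_{j+1}$.

Choose the largest multiple $m$ of 4 for which the size bound on $\cN_J$ is at
most $N$. Then $D_J=\Omega(N^{5J/(5J+3g)})=\Omega(N^{1-g/J})$. The acceptance
probabilities of a correct algorithm on the encodings of 0 and 1 differ by at
least $1/3-O(1/m)$. If it makes $T$ queries, security forces $2T\ge D_J$.
\end{proof}

\medskip

We can now return to the join. For large $k$, let $J$ be the greatest integer
with $4(CJ)^{5J}\le k$, and set $\varepsilon_k=g/J$. Then
$J=\Omega(\log k/\log\log k)$, which gives the estimate in (\ref{eq:main}).

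\begin{theorem}\label{thm:tables}
For every sufficiently large fixed $k$, deciding whether a chain join of $k$
indexed tables of $N$ rows is empty takes $\Omega(N^{1-\varepsilon_k})$ quantum
queries. So does producing a tuple of a nonempty join, and hence so does
sampling from it.
\end{theorem}

\begin{proof}
Take the network of Lemma~\ref{lem:outer}. Delete all vertices of its first and
last layers except the input and the output, and number its edges by distinct
integers. For a configuration $x$, represent each layer of edges by three
consecutive relations. An edge $e$ from $a$ to $b$ contributes to them the rows
\[
 (a,\,2e),\qquad(2e,\,2e+x_e),\qquad(2e+1,\,b)
\]
respectively. Extend the chain to $k$ relations by single rows that repeat the
output vertex. Pad every table to $N$ rows with fixed, fresh values larger than
all the others. The join is nonempty exactly when $x$ has an open path from
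input to output.

Only the middle relation of each triple depends on $x$. Its order under either
column is the order of the edge numbers, whatever $x$ may be. The answer to any
indexed query therefore depends on at most one bit $x_e$, and the query itself
determines $e$. Two queries to $x$ simulate it coherently, one to compute that
bit and one to erase it. Lemma~\ref{lem:outer} now gives the first claim. A
proposed tuple can be checked with $k$ queries, so an algorithm that produces
one also decides emptiness.
\end{proof}

Suppose instead that each relation is a subset of $[n]\times[n]$, stored as a
bit matrix, and that a query reads one bit. As in the connectivity bounds of
D\"urr, Heiligman, H{\o}yer and Mhalla \cite{DHHM}, hiding an entry in a row of
the matrix costs the algorithm a further factor $\sqrt n$. To prove this here
we use the general adversary bound. For a Boolean function $f$, let $\Adv(f)$
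be the minimum of $\max_x\sum_j\|v_{x,j}\|^2$ over families of vectors with
\begin{equation}\label{eq:adv}
 \sum_{j:\,x_j\ne x'_j}\langle v_{x,j},v_{x',j}\rangle=1
 \qquad\text{whenever }f(x)\ne f(x').
\end{equation}
The quantum query complexity of $f$ is $\Theta(\Adv(f))$ \cite{HLS,Reichardt}.

\begin{theorem}\label{thm:bitmaps}
For every sufficiently large fixed $k$, deciding whether a chain join of $k$
relations stored as $n\times n$ bit matrices is empty takes
$\Omega(n^{3/2-\varepsilon_k})$ quantum queries. The same bound holds for
deciding, from the adjacency matrix of a graph on $n$ vertices,
\begin{enumerate}
\item whether a directed graph has a path with $k$ edges;
\item whether two given vertices of an undirected graph are within distance
$k$;
\item for odd $k$, whether an undirected graph has a cycle with $k$ edges.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the same network with $N=\lfloor n/2\rfloor$. Let $E$ be its edge set, and
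let $f(x)$ say whether there is an open path from input to output. For a matrix
$B\in\{0,1\}^{E\times[2N]}$, represent each layer of edges by four consecutive
relations. An edge $e$ from $a$ to $b$ contributes $(a,e)$ to the first and
$(e,b)$ to the fourth. For each $w$ with $B_{e,w}=1$ it contributes $(e,w)$ to
the second and $(w,e)$ to the third. Extend the chain to $k$ relations as
before, and let $\Phi(B)$ say whether the join is nonempty. Every stored bit is
a constant or an entry of $B$.

For an injection $\pi:E\to[2N]$, let $B(x,\pi)$ have $x_e$ at position
$(e,\pi(e))$ and zeros elsewhere. Then $\Phi(B(x,\pi))=f(x)$. Take optimal
vectors $v$ for $\Phi$, let $\pi$ be uniform, and define
\[
 u_{x,e}=N^{(1-2x_e)/4}\bigoplus_\pi\sqrt{\Pr[\pi]}\;v_{B(x,\pi),(e,\pi(e))}.
\]
When $x_e\ne x'_e$, the two powers of $N$ cancel in
$\langle u_{x,e},u_{x',e}\rangle$. Averaging (\ref{eq:adv}) over the pairs
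$B(x,\pi)$, $B(x',\pi)$ then shows that the vectors $u$ satisfy (\ref{eq:adv})
for $f$. We claim that
\[
 \|u_{x,e}\|^2\le N^{-1/2}\,\E_\pi\sum_w\|v_{B(x,\pi),(e,w)}\|^2.
\]
For $x_e=1$ this is immediate. For $x_e=0$, condition on $B(x,\pi)$. Then
$\pi(e)$ is uniform among its zero columns, of which there are at least $N$,
and the claim follows. Summing over $e$ gives $\Adv(f)\le N^{-1/2}\Adv(\Phi)$.
With Lemma~\ref{lem:outer}, this proves the bound for joins.

The relations form a graph with layers $0,\dots,k$ and $O(n)$ vertices, whose
first and last layers are single vertices. The join is nonempty exactly when
this graph has a directed path with $k$ edges. Equivalently, the two end
vertices are within distance $k$ when directions are ignored. For odd $k$,
identify the two end vertices. Each step of a cycle changes the layer by $\pm1$
modulo $k$. For a cycle with $k$ edges, the sum of these changes is odd and
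divisible by $k$, so it is $\pm k$. Such a cycle passes through the layers in
order, and therefore exists exactly when the join is nonempty. Rescaling $n$ by
a constant gives the three statements.
\end{proof}

A classical computer decides the problem of Theorem~\ref{thm:tables} by reading
each row once. By (\ref{eq:upper}) and that theorem, the best quantum exponent
for finding or sampling a tuple of a chain join lies between
$1-O(\log\log k/\log k)$ and $1-1/(k+1)$. We have not determined it for any
particular $k$. Our constants are large, with $g=2662$, so the theorems improve
on earlier bounds only for very long chains. They also say nothing about stored
summaries that combine several tables, since such a summary could contain the
answer.

Each fixed join admits a polynomial quantum saving in queries, but no one
saving serves for all chain joins, with or without indices. As the chain grows,
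the quantum exponent tends to $1$ for tables, which is the classical exponent.
For bit matrices it tends to $3/2$, which Grover's search already attains when
applied to one vertex at a time.

\end{document}
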